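\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qtbar}{\overline{\Q(t)}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
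\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title[Powers of CM abelian varieties not isogenous to a Jacobian]{Powers of CM abelian varieties\\ not isogenous to a Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension $g\geq 4$, we give explicit CM abelian varieties with no power isogenous to a Jacobian. We also show that this is the typical behavior: it holds for a density one set of CM fields of degree $2g$, counted by defining polynomials. The main step is to prove that only finitely many powers of a Weyl CM abelian variety of dimension at least three are isogenous to the Jacobian of a smooth curve. The proofs use the Cartier operator and a comparison of the stable reductions of a curve at different primes.
\end{abstract}

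\maketitle

\section{Introduction}

An abelian variety of dimension at most three over an algebraically closed field is isogenous to a Jacobian, provided that curves of compact type are allowed, as they will be here. In each dimension $g\geq4$ this fails already for CM abelian varieties, by work of Chai--Oort \cite{CO12} and Tsimerman \cite{Tsi12}. Masser and Zannier \cite{MZ20} found Hodge generic examples over $\Qbar$.

To exclude all powers of an abelian variety, one has to deal with curves of unbounded genus. De Gaay Fortman and Schreieder \cite{dGFSc25} did this for a very general principally polarized complex abelian variety of dimension $g\geq4$. De Gaay Fortman and Shankar \cite[Theorem 1.1]{dGFSh25} then obtained examples over $\Qtbar$ for $g=2^d\geq16$, namely the generic points of certain special curves in the moduli space $\ca A_g$ of principally polarized abelian varieties.

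Our first theorem replaces these special curves by special points, and covers every possible dimension. We write $K^+$ for the maximal totally real subfield of a CM field $K$.

\begin{theorem}\label{theorem:explicit}
Let $g\geq4$ and let $K$ be a CM field of degree $2g$. Assume that $2$ splits completely in $K^+$, that one prime of $K^+$ above $2$ splits in $K$, and that the other $g-1$ are inert in $K$. If $A$ is an abelian variety with CM by $K$, then no power of $A$ is isogenous to a Jacobian. Such fields $K$ exist for every $g\geq4$.
\end{theorem}

Example \ref{example} gives such a field for $g=4$. For $g=2^d\geq16$ and a given $N$, \cite[Theorem 1.2]{dGFSh25} provides a Hodge generic point $[A]\in\ca A_g(\Qtbar)$ such that $A^n$ is not isogenous to a Jacobian for $n\leq N$. Theorem \ref{theorem:explicit} removes the restrictions on $g$ and on $n$.

\begin{corollary}\label{corollary:generic}
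For every $g\geq4$ there is a Hodge generic point $[A]\in\ca A_g(\Qtbar)$, not defined over $\Qbar$, such that no power of $A$ is isogenous to a Jacobian.
\end{corollary}

We next ask what happens without a condition at the prime $2$. A CM field of degree $2g$ is a \emph{Weyl CM field} if the Galois group of its Galois closure is as large as possible, that is, equal to $W_g=\{\pm1\}^g\rtimes\mathfrak S_g$; see \cite{CO12}.

\begin{theorem}\label{theorem:finite}
Let $A$ be an abelian variety of dimension $g\geq3$ with CM by a Weyl CM field. Then there are only finitely many $n$ such that $A^n$ is isogenous to the Jacobian of a smooth curve.
\end{theorem}

Theorem \ref{theorem:bound} gives an explicit bound, for a larger class of CM abelian varieties. Questions of this kind go back to Ekedahl and Serre \cite{ES93}. The closest earlier result that we know is due to Chen, Lu and Zuo \cite{CLZ17}, whose genus bounds require the degree of the field of definition to be bounded. In Theorem \ref{theorem:finite}, both the field of definition and the degree of the isogeny are arbitrary.

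For $y>0$, let $\ca P_g(y)$ be the finite set of monic polynomials $f\in\Z[x]$ of degree $g$ with $g$ distinct roots in the interval $(-y,0)$. If such an $f$ is irreducible, then $K_f=\Q[x]/(f(x^2))$ is a CM field of degree $2g$, and every CM field of degree $2g$ arises in this way.

\begin{theorem}\label{theorem:density}
Let $g\geq4$. Consider the polynomials $f\in\ca P_g(y)$ such that $K_f$ is a Weyl CM field and no abelian variety with CM by $K_f$ has a power isogenous to a Jacobian. Their proportion in $\ca P_g(y)$ tends to $1$ as $y\to\infty$.
\end{theorem}

We do not know whether the exceptional Weyl CM fields are finite in number, nor whether Theorem \ref{theorem:finite} holds for $g\leq2$. J.~Chen \cite{Che26} has recently announced the Coleman--Oort conjecture in genus at least $1000$, and hence the finiteness of the set of CM curves in each such genus. That statement treats one genus at a time and does not by itself exclude any given CM abelian variety. We do not use it.

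\subsection{Outline of proof}
The reductions modulo $p$ of the abelian varieties isogenous to a CM abelian variety have $p$-divisible groups that are defined over a fixed finite field. This phenomenon underlies Oort's examples of abelian varieties without a CM lift \cite{Oor92}, see also \cite{CCO14}, and the finiteness theorems of Kisin, Lam, Shankar and Srinivasan \cite{KLSS21}. We use it to obtain relations for the Cartier operator that hold on the isogeny class of $A^n$ and do not depend on $n$. In the situation of Theorem \ref{theorem:explicit}, they force an $a$-number which is too large for a curve in characteristic two (Section \ref{section:explicit}).

For Theorem \ref{theorem:finite}, let $JX$ be isogenous to $A^n$. At a place where $A$ has $p$-rank zero, the Cartier operator is nilpotent of bounded order. A theorem of Re \cite{Re01} then bounds the genus of each component of the stable reduction of $X$ (Section \ref{section:cartier}). The main difficulty is to bound the number of components. At suitable primes, the components define idempotents in $\End(JX)\otimes\Q$, and the idempotents from different primes commute. A counting argument produces a prime $p$, a component $Y$ at $p$, and a $p$-integral idempotent that cuts out most of $JY$ (Section \ref{section:finite}). It defines a morphism which contracts all other components, and the singularities that this creates on $Y$ have bounded $\delta$-invariant (Section \ref{section:contraction}). This bounds the genus of $X$.

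The resulting bound on $n$ depends only on the splitting of finitely many primes. To prove Theorem \ref{theorem:density}, it therefore remains to treat each $n$ separately. Here we follow Chai and Oort \cite{CO12} in applying the Andr\'e--Oort theorem to Weyl CM points, and we exclude the special subvarieties that arise by the method of Hain \cite{Hai99} and de Jong--Zhang \cite{dJZ07} (Sections \ref{section:fixed} and \ref{section:density}).

\section{Notation and conventions}

Curves are projective and connected. A \emph{Jacobian} is a product of Jacobians of smooth curves. We put $\End^0=\End\otimes\Q$. An abelian variety $A$ in characteristic zero \emph{has CM by $K$} if $K\subset\End^0(A)$ is a product of CM fields with $[K:\Q]=2\dim A$. After an isogeny we may, and will, assume that $\OO_K\subset\End(A)$. We take CM abelian varieties to be defined over $\Qbar\subset\CC$. Whether a power is isogenous to a Jacobian does not change under extension of the algebraically closed base field.

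A place $v$ of $\Qbar$ above $p$ has valuation ring $\OO_v$ and residue field $\overline\F_p$. A CM abelian variety $A$ extends to an abelian scheme over $\OO_v$, whose special fiber we denote by $A_v$. Let $X$ be a smooth curve such that $JX$ has CM. The semistable reduction of $X$ at $v$ is then of compact type. Its irreducible components $Y$ of positive genus are called the \emph{components of $X$ at $v$}. We have $(JX)_v=\prod_YJY$ as principally polarized abelian varieties.

Dieudonn\'e modules are contravariant, with Frobenius $\sF$ and Verschiebung $\sV$. A $p$-divisible group with Dieudonn\'e module $M$ has dimension $\dim M/\sF M$ and \emph{$a$-number} $\dim M/(\sF M+\sV M)$. For the Jacobian of a smooth curve $Y$ we have $M/pM=H^1_{\mathrm{dR}}(Y)$, and $\sV$ restricts to the Cartier operator $\ca C$ on $H^0(Y,\Omega_Y)$, see \cite{Oda69}. Moreover, $a(JY)=\dim\ker\ca C$.

\section{CM abelian varieties with large \texorpdfstring{$a$}{a}-number at two}\label{section:explicit}

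This section contains the proofs of Theorem \ref{theorem:explicit} and Corollary \ref{corollary:generic}. The first lemma is well known, cf.\ \cite{SV87}.

\begin{lemma}\label{lemma:clifford}
A smooth curve $Y$ of genus $\gamma\geq1$ over $\overline\F_2$ satisfies $2a(JY)\leq\gamma+1$.
\end{lemma}

\begin{proof}
The kernel of $\ca C$ is the space of global sections of the sheaf of locally exact forms $\mathrm{Fr}_*\OO_Y/\OO_{Y^{(2)}}$. This is a line bundle on $Y^{(2)}$ with Euler characteristic zero, hence of degree $\gamma-1$. Now apply Clifford's theorem.
\end{proof}

\begin{proposition}\label{proposition:anumber}
Let $K$ and $A$ be as in Theorem \ref{theorem:explicit} and let $v$ be a place above $2$. Then $A_v$ is simple. If $B$ is an abelian variety over $\Qbar$ isogenous to $A^n$, then $a(B_v)=n(g-1)$.
\end{proposition}

\begin{proof}
Let $C$ be the completion of $\Qbar$ at $v$, and put $W=W(\F_4)\subset\OO_C$. Over $\OO_C$, the group $A[2^\infty]$ is the product of the groups $A[\mathfrak p^\infty]$, where $\mathfrak p$ runs over the primes of $K$ above $2$. The height of $A[\mathfrak p^\infty]$ is $[K_{\mathfrak p}:\Q_2]$, and its dimension is the number of embeddings $K\to C$ in the CM type that induce $\mathfrak p$. Each prime of $K^+$ above $2$ is induced by a unique embedding $K^+\to C$, and exactly one extension of this embedding to $K$ lies in the CM type. So the split prime contributes $\Q_2/\Z_2\times\mu_{2^\infty}$. Each inert prime contributes a group of dimension one and height two with an action of $W$. By \cite{Lub64}, such a group is isomorphic over $\OO_C$ to the Lubin--Tate group $\Lambda$ over $W$ with $[2](x)=2x+x^4$; see also \cite[Proposition 3.7.4]{CCO14}. Thus $A[2^\infty]$ is the base change to $\OO_C$ of
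\[
\ca G=\Q_2/\Z_2\times\mu_{2^\infty}\times\Lambda^{g-1}.
\]
In particular, $A_v$ has $2$-rank one. It is isogenous to a power of a simple abelian variety, because $\End^0(A_v)$ contains a field of degree $2g$. Hence it is simple.

Let $L$ be the field generated over $W[1/2]$ by the torsion points of $\Lambda$. By \cite{LT65}, it is totally ramified over $W[1/2]$, and it is the subfield of the maximal abelian extension fixed by the Artin symbol of $2$. On $\mu_{2^\infty}$, this symbol acts as the symbol of the norm $4\in\Q_2^\times$, that is, trivially. So all torsion points of $\ca G$ are rational over $L$.

Over $\OO_C$, the group $B[2^\infty]$ is the quotient of $\ca G^n$ by the schematic closure of a finite group of torsion points. This closure, and hence the quotient, is defined over the ring of integers of a finite subextension of $L/W[1/2]$. That ring has residue field $\F_4$. Therefore $B_v[2^\infty]$ has a model over $\F_4$ which is isogenous \emph{over $\F_4$} to $\ca G^n_{\F_4}$. Let $M$ be the Dieudonn\'e module of the local-local part of this model. The $4$-power Frobenius of $\Lambda_{\F_4}$ is multiplication by $2$, so $\sF^2=2$ on $M$. This means that $\sF=\sV$ on $M$, and we get
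\[
a(B_v)=\dim M/(\sF M+\sV M)=\dim M/\sF M=n(g-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:explicit}]
Suppose that $A^n$ is isogenous to a Jacobian $B$, and let $v$ be a place above $2$. Then $B_v=JY_1\times\dots\times JY_s$ for smooth curves $Y_i$ of positive genus. As $A_v$ is simple, each $Y_i$ has genus at least $g$, so $s\leq n$. Proposition \ref{proposition:anumber} and Lemma \ref{lemma:clifford} give
\[
2n(g-1)=\sum_{i=1}^s2a(JY_i)\leq ng+s\leq n(g+1).
\]
Hence $g\leq3$, a contradiction.

To construct $K$, choose a monic polynomial of degree $g$ over $\Q$ which is close to $(x-1)\cdots(x-g)$ over $\R$ and over $\Q_2$, and close to $x^g-3$ over $\Q_3$. It defines a totally real field $K^+$ of degree $g$ in which $2$ splits completely. Take a totally negative $\beta\in K^+$ which is close to $1$ at one prime above $2$ and close to $5$ at the others, and put $K=K^+(\sqrt\beta)$.
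\end{proof}

\begin{example}\label{example}
Let $s=(1+\sqrt{17})/2$ and $t=(1+\sqrt{33})/2$, and put
\[
K=\Q(s,t,\alpha),\qquad \alpha^2+\alpha+st+7=0.
\]
All conjugates of $st+7$ exceed $1/4$, so $K$ is a CM field of degree $8$. Since $s^2=s+4$ and $t^2=t+8$, the field $\Q(s,t)$ has four primes above $2$, at which $(s,t)$ reduces to the four elements of $\F_2^2$. The equation for $\alpha$ reduces to $\alpha^2+\alpha=0$ at one of them, and to $\alpha^2+\alpha+1=0$ at the other three. So no power of an abelian fourfold with CM by $K$ is isogenous to a Jacobian.
\end{example}

\begin{proof}[Proof of Corollary \ref{corollary:generic}]
Let $\ca A_{g,[3]}$ be the moduli space with symplectic level $3$ structure. Choose a point $x\in\ca A_{g,[3]}(\Qbar)$ whose abelian variety is as in Theorem \ref{theorem:explicit}, a Hodge generic point $x'\in\ca A_{g,[3]}(\Qbar)$ (these exist, see e.g.\ \cite{MZ20}), and a closed irreducible one-dimensional subvariety $S$ over $\Qbar$ through $x$ and $x'$. The generic point of $S$ is Hodge generic. Let $A$ be the geometric generic fiber of the universal family over $S$, and suppose that $A^n$ is isogenous to $\prod JX_i$. Over some smooth finite cover of $S$, the curves $X_i$ and the isogeny are defined at the generic point, and the $X_i$ have semistable reduction. The isogeny extends to the N\'eron models, which are abelian schemes. Its fiber at a point above $x$ contradicts Theorem \ref{theorem:explicit}.
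\end{proof}

\section{The Cartier operator at places of \texorpdfstring{$p$}{p}-rank zero}\label{section:cartier}

We now prove a less precise version of Proposition \ref{proposition:anumber} that applies at all places of $p$-rank zero. Throughout this section, $A$ is an abelian variety of dimension $g$ with CM by $K$, and
\begin{equation}\label{equation:r}
r=2^{g+1}g.
\end{equation}

\begin{proposition}\label{proposition:nilpotent}
Let $v$ be a place above $p$ such that $A_v$ has $p$-rank zero. Let $B$ be an abelian variety over $\Qbar$ isogenous to $A^n$, and let $M'$ be the Dieudonn\'e module of $B_v$. Then $\sV^rM'\subset pM'$.
\end{proposition}

\begin{proof}
The reflex field $E$ of the CM type of $A$ has degree at most $2^g$. So there is an element $\sigma\in\Gal(\Qbar/E)$ that fixes $v$ and induces $x\mapsto x^q$ on the residue field, where $q=p^f$ with $1\leq f\leq2^g$. The conjugate $A^\sigma$ has the same CM type as $A$. Hence every $\OO_K$-linear map between their integral homology groups in degree one comes from a homomorphism. It follows that the $\OO_K$-linear isomorphism of Tate modules $\sigma\colon T_pA\to T_pA^\sigma$ is induced by an element of $\Hom(A,A^\sigma)\otimes\Z_p$, and similarly for its inverse. We obtain an isomorphism
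\[
\beta\colon A[p^\infty]\xrightarrow{\ \sim\ }A^\sigma[p^\infty]
\]
of $p$-divisible groups over $\OO_v$ that agrees with $\sigma$ on $\Qbar$-points.

Put $\ca G=A_v[p^\infty]$ and $\ca G'=B_v[p^\infty]$. Then $\ca G'=\ca G^n/\ca H_v$, where $\ca H$ is the schematic closure over $\OO_v$ of a finite subgroup $H\subset A^n[p^\infty](\Qbar)$. Since $\beta(H)=\sigma(H)$, we have $\beta(\ca H)=\ca H^\sigma$. The special fiber of $\ca H^\sigma$ is $\ca H_v^{(q)}$. So the reduction $\beta_v\colon\ca G\to\ca G^{(q)}$ induces an isomorphism $\beta'_v\colon\ca G'\to\ca G'^{(q)}$. Composing with the $q$-Verschiebung, we get endomorphisms
\[
\varpi=\mathrm{Ver}_q\circ\beta_v\in\End(\ca G),\qquad
\varpi'=\mathrm{Ver}_q\circ\beta'_v\in\End(\ca G'),
\]
which are compatible with the isogeny $\ca G^n\to\ca G'$.

On the Dieudonn\'e module $M$ of $\ca G$, the endomorphism $\varpi$ acts as the product of $\sV^f$ and a semilinear bijection that commutes with $\sV$. Thus $\varpi^jM=\sV^{fj}M$ for all $j\geq1$, and likewise $\varpi'^jM'=\sV^{fj}M'$. As the $p$-rank is zero, $\sV$ is nilpotent on $M/pM$. Hence the characteristic polynomial $\chi\in\Z_p[T]$ of $\varpi$ on $M$ is congruent to $T^{2g}$ modulo $p$. From $\chi(\varpi)=0$ we get $\chi(\varpi')=0$, so $\varpi'^{2g}\in p\End(\ca G')$. Therefore $\sV^{2gf}M'\subset pM'$, and $2gf\leq r$.
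\end{proof}

We combine this with the following result.

\begin{theorem}[Re \cite{Re01}]\label{theorem:re}
Let $Y$ be a smooth curve of genus $\gamma$ over $\overline\F_p$. If $\ca C^r=0$ on $H^0(Y,\Omega_Y)$, then $\gamma\leq p^r(p^r-1)/2$.
\end{theorem}

\begin{corollary}\label{corollary:components}
Let $v$ be a place above $p$ such that $A_v$ has $p$-rank zero. Let $X$ be a smooth curve over $\Qbar$ such that $JX$ is an isogeny factor of a power of $A$. Then each component of $X$ at $v$ has genus at most $p^{2r}$.
\end{corollary}

\begin{proof}
Choose $B'$ such that $B=JX\times B'$ is isogenous to a power of $A$. The Jacobian of a component $Y$ is a direct factor of $B_v$. So $\ca C^r=0$ on $H^0(Y,\Omega_Y)$ by Proposition \ref{proposition:nilpotent}, and Theorem \ref{theorem:re} applies.
\end{proof}

\section{Contracting all but one component}\label{section:contraction}

The purpose of this section is Proposition \ref{proposition:contraction}, which bounds the genus of a curve in terms of a single component of its reduction. Let $k$ be an algebraically closed field of characteristic different from two. We begin with a local estimate.

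\begin{lemma}\label{lemma:delta}
Let $\psi\colon Y\to B$ be a morphism from a smooth curve of genus $\gamma\geq1$ to an abelian variety over $k$. Assume that $U=\psi^*H^0(B,\Omega_B)$ has dimension $\rho>(2\gamma+1)/3$. Let $P\in Y(k)$, let $b$ be the smallest order at $P$ of a form in $U$, and let $S$ be the image of $\widehat\OO_{B,\psi(P)}$ in $\widehat\OO_{Y,P}$. Then
\[
\dim_k\widehat\OO_{Y,P}/S\leq6\gamma b.
\]
\end{lemma}

\begin{proof}
We write $\ord$ for the order at $P$.

\emph{Step 1. We construct a uniformizer from $U$.} The nonzero forms in $U$ have $\rho$ different orders, all between $0$ and $2\gamma-2$. As $3(\rho-1)>2\gamma-2$, there are $\omega_1,\omega_2\in U$ such that $f=\omega_1/\omega_2$ has order $1$ or $2$. Note that $\ord(df)=\ord(f)-1$.

There is also a form $\omega_3\in U$ of even order $2i$. Indeed, the orders of the regular forms on $Y$ are the numbers $j-1$, where $j$ runs over the $\gamma$ gaps of the Weierstrass semigroup at $P$. Let $m$ be the smallest odd element of this semigroup. If $j<m$ is an even gap then $j-1$ is an odd gap, and if $j>m$ is an even gap then $j-m$ is an odd gap. So there are at most twice as many even gaps as odd ones, and the number of even gaps is at most $2\gamma/3<\rho$.

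Put $t=f$ if $\ord(f)=1$, and $t=f^i\,df/\omega_3$ if $\ord(f)=2$. In both cases $\widehat\OO_{Y,P}=k[[t]]$.

\emph{Step 2. We choose a separable projection.} Let $z_1,\dots,z_d\in S$ be the pull-backs of local coordinates at $\psi(P)$. The forms $dz_j$ generate the same $S$-module as $U$. So $\ord(dz_j)\geq b$ for all $j$, with equality for one of the $z_j$, which we call $z$. The extension $k((t))/k((z))$ is separable, its degree is $e=\ord(z)\leq b+1$, and its different has order $b\leq2\gamma-2$. Extend $\ord$ and the derivation $\partial=d/dz$ to a separable closure. Both extensions are unique, and hence compatible with the Galois action over $k((z))$.

Let $\sigma$ be one of the $e-1$ embeddings of $k((t))$ over $k((z))$ other than the inclusion. The different has order $\sum_\sigma\ord(\sigma t-t)$, so
\begin{equation}\label{equation:different}
\ord(\sigma t-t)\leq b<2\gamma.
\end{equation}
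Write the compositum of $k((t))$ and $k((\sigma t))$ as $k((t'))$. Its different over $k((z))$ divides the product of the two differents, so $\ord(dz/dt')\leq2b$. Since $\ord(t')\leq1$, this gives
\begin{equation}\label{equation:derivative}
\ord(\partial y)\geq\ord(y)-1-2b\geq\ord(y)-4\gamma\qquad\text{for all }y\in k((t')).
\end{equation}

\emph{Step 3. For each $\sigma$ there is an $a\in S$ with $\ord(\sigma a-a)<12\gamma$.} Suppose not. For $y\in k((t))^\times$, put $\epsilon(y)=\ord(\sigma y-y)-\ord(y)$. For every $c>0$, the elements with $\epsilon(y)\geq c$ form a multiplicative group.

Let $\omega\in U$ be nonzero, and write $y=\omega/dz=\sum_ja_j\partial z_j$ with $a_j\in S$. Then
\[
\sigma y-y=\sum_j(\sigma a_j-a_j)\,\sigma(\partial z_j)+\sum_ja_j\,\partial(\sigma z_j-z_j).
\]
We have $\ord(\partial z_j)\geq0$, so $\ord(\sigma y-y)\geq8\gamma$ by \eqref{equation:derivative}. As $\ord(y)\leq2\gamma$, we find $\epsilon(\omega/dz)\geq6\gamma$. It follows that $\epsilon(f)\geq6\gamma$. Applying \eqref{equation:derivative} to $\sigma f-f$ and using $\ord(\partial f)\leq\ord(f)$, we get $\epsilon(\partial f)\geq2\gamma$. Now $t$ is a product of powers of $f$, $\partial f$ and $\omega_3/dz$. Hence $\epsilon(t)\geq2\gamma$, which contradicts \eqref{equation:different}.

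\emph{Step 4. Conclusion.} The $k$-vector space $S$ is not a finite union of proper subspaces. So a single $a\in S$ satisfies $\ord(\sigma a-a)<12\gamma$ for all $\sigma$. The subring $k[[z]][a]\subset S$ is then an order in $k((t))$. The $z$-adic valuation of its discriminant is $\sum_\sigma\ord(\sigma a-a)$, and this is at least twice its colength in $k[[t]]$. Therefore
\[
2\dim_kk[[t]]/S\leq12\gamma(e-1)\leq12\gamma b.\qedhere
\]
\end{proof}

\begin{proposition}\label{proposition:contraction}
Let $\OO$ be a complete discrete valuation ring with residue field $k$. Let $\ca X$ be a regular semistable curve over $\OO$ with a section, with smooth generic fiber $X$ of genus $G$ and with special fiber of compact type. Let $\ca J$ be its Jacobian, and let $Y\subset\ca X_k$ be a component of genus $\gamma\geq1$. Suppose that $\phi\in\End(\ca J)$ has the following properties:
\begin{enumerate}
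\item $\phi_k$ vanishes on the Jacobian of every component other than $Y$;
\item the differential of $\phi_k$ has rank $\rho>(2\gamma+1)/3$.
\end{enumerate}
Then $G\leq12\gamma^2$.
\end{proposition}

\begin{proof}
The Abel--Jacobi map of $X$ extends to a morphism $\ca X\to\ca J$, because $\ca X$ is regular and the fibers of $\ca J$ contain no rational curves. On each component $Z$ of $\ca X_k$, it restricts to a translate of the Abel--Jacobi map $Z\to JZ\subset\ca J_k$. Let $\psi\colon\ca X\to\ca J$ be its composition with $\phi$. Then $\psi$ is finite on $X$ and on $Y$, and it contracts the other components of $\ca X_k$. The space $U=(\psi|_Y)^*H^0(\ca J_k,\Omega)$ has dimension $\rho$.

Let $\ca X\to\ca X'\to\ca J$ be the Stein factorization. The scheme $\ca X'$ is normal, proper and flat over $\OO$, with generic fiber $X$. Its special fiber $Y'$ is irreducible, generically reduced and without embedded points. So $Y'$ is an integral curve of arithmetic genus $G$, with normalization $Y$. The dual graph of $\ca X_k$ is a tree, hence each connected component of the contracted locus meets $Y$ in a single point. Thus $Y\to Y'$ is bijective, and
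\[
G-\gamma=\sum_{P\in Y(k)}\dim_k\widehat\OO_{Y,P}/\widehat\OO_{Y',P}.
\]
As $\psi|_Y$ factors through $Y'$, the ring $\widehat\OO_{Y',P}$ contains the image of $\widehat\OO_{\ca J_k,\psi(P)}$. By Lemma \ref{lemma:delta}, the summand at $P$ is at most $6\gamma b_P$, where $b_P$ is the smallest order at $P$ of a form in $U$. Since $\sum_Pb_P\leq2\gamma-2$, we conclude that $G\leq\gamma+6\gamma(2\gamma-2)\leq12\gamma^2$.
\end{proof}

\section{Stable reductions at different primes}\label{section:finite}

We can now prove an effective form of Theorem \ref{theorem:finite}.

\begin{definition}
Let $A$ be a CM abelian variety. An odd prime $p$ is \emph{admissible} for $A$ if there is a place $v$ above $p$ such that $A_v$ has $p$-rank zero and the specialization map $\End^0(A)\to\End^0(A_v)$ is bijective.
\end{definition}

\begin{theorem}\label{theorem:bound}
Let $A$ be a CM abelian variety of dimension $g$, and let $r=2^{g+1}g$. Let $p_0,\dots,p_m$ be distinct admissible primes for $A$, where $m\geq5p_0^{2r}$. If $X$ is a smooth curve over $\Qbar$ such that $JX$ is an isogeny factor of a power of $A$, then the genus of $X$ is at most $12\max_jp_j^{4r}$.
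\end{theorem}

\subsection{Idempotents attached to components}
Let $X$ be as in the theorem, of genus $G\geq1$. Put $J=JX$, $R=\End(J)$ and $D=\End^0(J)$. For each $j$, choose a place $v_j$ above $p_j$ as in the definition. Since $J$ is cut out of a power of $A$ by an idempotent, specialization identifies $D$ with $\End^0(J_{v_j})$. This identification respects the Rosati involutions. For an idempotent $e\in D$, let $|e|$ be the dimension of its image in $J$. This is also the dimension of its image in $J_{v_j}$, as one sees on an $\ell$-adic Tate module.

The ring $R_j=\End(J_{v_j})$ is an order in $D$ that contains $R$, and
\begin{equation}\label{equation:orders}
R_j[1/p_j]=R[1/p_j].
\end{equation}
Indeed, if an element of $R$ is divisible in $R_j$ by a prime $\ell\neq p_j$, then it kills $J_{v_j}[\ell]\simeq J[\ell]$, so it is divisible by $\ell$ in $R$.

Each component $Y$ of $X$ at $v_j$ defines a projector $e_Y\in R_j$ onto $JY$. These projectors form a set $\ca E_j\subset D$ of mutually orthogonal idempotents with sum $1$, each fixed by the Rosati involution. The next lemma rests on the same positivity as the classical uniqueness of the decomposition of a positive definite lattice into indecomposable ones.

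\begin{lemma}\label{lemma:commute}
The elements of $\ca E_0\cup\dots\cup\ca E_m$ commute with each other.
\end{lemma}

\begin{proof}
Consider the lattice $\widetilde R=R_0+\dots+R_m\subset D$. By \eqref{equation:orders}, its localization at $p_j$ is that of $R_j$, and its localization at any other prime is that of $R$. So $\widetilde R$ is an order.

Let $e$ and $e'$ be two of the idempotents. They act on $H_1(J(\CC),\R)$ as orthogonal projections for the inner product given by the polarization. Hence $ee'e$ is self-adjoint with eigenvalues in $[0,1]$. As $ee'e\in\widetilde R$, its characteristic polynomial has integer coefficients. The product of its nonzero eigenvalues is thus a positive integer, so they all equal $1$, and $ee'e$ is idempotent. For $x=(1-e)e'e$ this gives $x^*x=ee'e-(ee'e)^2=0$. Therefore $e'e=ee'e$, and taking adjoints yields $ee'=ee'e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:bound}]
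Let $\ca F_j$ be the set of nonzero products $e_0e_1\cdots e_j$ with $e_i\in\ca E_i$. By Lemma \ref{lemma:commute}, it consists of mutually orthogonal idempotents with sum $1$. In particular $\#\ca F_j\leq G$. Corollary \ref{corollary:components} at $v_0$ and \eqref{equation:orders} show that, for $1\leq j\leq m$,
\begin{equation}\label{equation:small}
|e|\leq p_0^{2r}\quad\text{and}\quad e\in R\otimes\Z_{(p_j)}\qquad\text{for all }e\in\ca F_{j-1}.
\end{equation}

We say that $e\in\ca F_{j-1}$ \emph{breaks at step $j$} if $ee_Y\neq0$ for at least two of the projectors $e_Y\in\ca E_j$. The number of such $e$ is at most $\#\ca F_j-\#\ca F_{j-1}$. So there is a step $j\in\{1,\dots,m\}$ at which at most $G/m$ idempotents break. Let $w$ be their sum. Then
\[
\sum_Y|e_Yw|=|w|\leq\frac{p_0^{2r}G}{m}\leq\frac G5=\frac15\sum_Y|e_Y|,
\]
where $Y$ runs over the components of $X$ at $v_j$. Choose a component $Y$, of genus $\gamma=|e_Y|$, such that $|e_Yw|\leq\gamma/5$. The idempotent $u=e_Y(1-w)$ satisfies $|u|\geq4\gamma/5$. If $e\in\ca F_{j-1}$ does not break, then $e_Ye\in\{0,e\}$. Hence $u$ is a sum of elements of $\ca F_{j-1}$, and \eqref{equation:small} gives $u\in R\otimes\Z_{(p_j)}$.

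The algebra $\End^0(JY)=e_YDe_Y$ is also the endomorphism algebra of an abelian variety of dimension $\gamma$ in characteristic zero. So $JY$, which has $p_j$-rank zero, is not an elliptic curve. Thus $\gamma\geq2$, which implies
\[
|u|\geq\lceil4\gamma/5\rceil>(2\gamma+1)/3.
\]

Choose a number field over which $X$ and the elements of $R$ are defined, and over which $X$ has a point and semistable reduction. Let $\OO$ be the completed strict henselization of its ring of integers at $v_j$. Let $\ca X$ be a regular semistable model of $X$ over $\OO$, with Jacobian $\ca J$. Take an integer $N$ prime to $p_j$ such that $\phi=Nu$ lies in $R=\End(\ca J)$. As $u=ue_Y$, the reduction of $\phi$ vanishes on the Jacobians of the components other than $Y$. The element $u$ acts as an idempotent on the free $\OO$-module $\Lie(\ca J)$, so it has the same rank $|u|$ on both fibers. Hence the differential of the reduction of $\phi$ has rank $|u|$. By Proposition \ref{proposition:contraction} and Corollary \ref{corollary:components}, we get $G\leq12\gamma^2\leq12p_j^{4r}$.
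\end{proof}

\subsection{Admissible primes for Weyl CM fields}

\begin{lemma}\label{lemma:weyl}
Let $A$ have CM by a Weyl CM field $K$ of degree $2g\geq6$. Then $A$ is simple. If $p$ is an odd prime such that $p\OO_K=\mathfrak p\overline{\mathfrak p}$ for a prime ideal $\mathfrak p\neq\overline{\mathfrak p}$, then $p$ is admissible for $A$.
\end{lemma}

\begin{proof}
The field $K$ has no proper CM subfield. For suppose that two distinct embeddings $\tau,\tau'$ of $K$ agree on a CM subfield. Then $\tau'\neq\overline\tau$, so some sign change in $W_g$ fixes $\tau$ and sends $\tau'$ to $\overline{\tau'}$. Hence $\tau'$ and $\overline{\tau'}$ agree on the subfield, which is absurd. In particular, $A$ is simple.

For a place $v$ above $p$, the embeddings $K\to\Qbar$ that induce $\mathfrak p$ form a CM type. Since $W_g$ permutes the CM types transitively, we can choose $v$ so that this type has exactly one element in common with the CM type of $A$. By the Shimura--Taniyama formula, $A_v$ has slopes $1/g$ and $1-1/g$. So $A_v$ has $p$-rank zero and, as $g\geq3$, it is not supersingular. The field $K$ is its own centralizer in $\End^0(A_v)$, so it contains the center. The center contains the Frobenius endomorphism over a large finite field, which is not totally real. Hence the center is a CM subfield of $K$, and therefore equals $K$. It follows that $\End^0(A_v)=K$.
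\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:finite}]
The primes in Lemma \ref{lemma:weyl} are the odd unramified primes whose Frobenius class is that of a $g$-cycle in $\mathfrak S_g\subset W_g$. There are infinitely many of them by Chebotarev's theorem, so Theorem \ref{theorem:bound} applies.
\end{proof}

\section{Special subvarieties through powers of Weyl CM points}\label{section:fixed}

In this section the exponent $n$ is fixed. We prove the following.

\begin{proposition}\label{proposition:fixed}
Let $g\geq4$ and $n\geq1$. There is a finite Galois extension $L/\Q$ with the following property. Let $K$ be a Weyl CM field of degree $2g$ whose Galois closure is linearly disjoint from $L$, and let $A$ have CM by $K$. Then $A^n$ is not isogenous to the Jacobian of a smooth curve.
\end{proposition}

Put $G=ng$. Let $\ca T^\circ\subset\ca A_G$ be the locus of Jacobians of smooth curves, and $\ca T$ its closure. The next lemma is a case of the theorem of Hain and de Jong--Zhang \cite{Hai99,dJZ07}, whose argument we recall.

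\begin{lemma}\label{lemma:hain}
Let $S\subset\ca A_G$ be a special subvariety of positive dimension whose generic Mumford--Tate group has a $\Q$-simple adjoint group. Assume that each irreducible factor of its symmetric domain $\ca D$ is the domain of one of the groups
\begin{equation}\label{equation:list}
\SU(m,m)\ \ (m\geq4),\qquad\Sp_{2m}(\R)\ \ (m\geq4),\qquad\SO^*(2m)\ \ (m\geq5).
\end{equation}
If $S$ meets $\ca T^\circ$, then $S\not\subset\ca T$.
\end{lemma}

\begin{proof}
Suppose that $S\subset\ca T$. Choose a smooth finite cover $Z=\Gamma\backslash\ca D$ of $S$ that maps to $\ca A_{G,[3]}$, with $\Gamma$ neat. The group $\Gamma$ is an irreducible lattice in a semisimple Lie group of real rank at least two. The proper boundary components of the domains \eqref{equation:list} have complex codimension at least $2m-1$, $m$ and $2m-3$, respectively. So the boundary of the Baily--Borel compactification $Z^*$ has codimension at least three.

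By Berndt and Olmos \cite{BO21}, the minimal real codimension of a proper totally geodesic submanifold in these domains is $2m$, $2m-2$ and $2m-2$, respectively, hence at least six. A totally geodesic submanifold of $\ca D$ of real codimension at most four therefore contains all the irreducible factors through any of its points, and so equals $\ca D$. The decomposable locus in $\ca D$ is a locally finite union of totally geodesic complex submanifolds, and they are proper because $S$ meets $\ca T^\circ$. It follows that the preimage $Z^\circ\subset Z$ of $\ca T^\circ$ has complement of complex codimension at least three in $Z^*$.

The hyperelliptic locus in $Z^\circ$ is closed. It contains no complete curve, as the moduli space of smooth hyperelliptic curves is affine. If it had a component of codimension at most one, then a general one-dimensional linear section of the closure of that component in $Z^*$ would be such a curve. Hence the non-hyperelliptic locus $Z'\subset Z^\circ$ has complement of codimension at least two in $Z$, and $\pi_1(Z')=\Gamma$. Away from the hyperelliptic locus, the Torelli map with level structure is an \'etale double cover of its image. So a connected \'etale cover of $Z'$ of degree at most two carries a family of smooth curves with the given Jacobians. This yields a homomorphism from a finite index subgroup of $\Gamma$ to the mapping class group, whose image is infinite because the monodromy on homology is. But Farb and Masur \cite{FM98} proved that every homomorphism from an irreducible lattice of real rank at least two to a mapping class group has finite image.
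\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:fixed}]
By the Andr\'e--Oort theorem for $\ca A_G$ \cite{Tsi18}, the Zariski closure of the set of CM points of $\ca T^\circ$ is a finite union of special subvarieties $S_i\subset\ca T$. Let $L$ be a finite Galois extension of $\Q$ that splits the generic Mumford--Tate groups of all the $S_i$.

Let $K$ and $A$ be as in the statement, and suppose that $A^n$ is isogenous to $JX$ with $X$ smooth. Then $x=[JX]$ lies in some $S_i$. Let $H$ be the generic Mumford--Tate group of $S_i$, and lift $x$ to a point $h$ of the symmetric domain of $S_i$. This embeds the Hodge group $T$ of $A$ in $H$.

The group $T$ is a nontrivial subtorus of the norm one torus of $K/K^+$. The character group of the latter is $\Z^g$, with basis given by the CM type, and the Galois group acts on it through $W_g$ by signed permutations. As $\Q^g$ is an irreducible representation of $W_g$, the two tori coincide. Modulo scalars, the Hodge cocharacter is $\mu=\frac12(1,\dots,1)$. By linear disjointness, $\Gal(\Qbar/L)$ still acts through all of $W_g$. In particular $T_L$ is not split, so $H$ is not a torus.

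Choose a $\Q$-simple factor $H'$ of $H^{\mathrm{ad}}$. The domain of $S_i$ splits accordingly as $\ca D\times\ca D'$, where $\ca D$ belongs to $H'$ and has positive dimension. The component $h'\in\ca D'$ of $h$ is a special point. So the image of $\ca D\times\{h'\}$ is a special subvariety $S$ with $x\in S\subset\ca T$, whose generic Mumford--Tate group has adjoint group $H'$. By Lemma \ref{lemma:hain}, it suffices to show that every irreducible factor $\ca D_0$ of $\ca D$ appears in \eqref{equation:list}.

The factor $\ca D_0$ corresponds to a split simple factor $H_0$ of $H'_L$, to which $\mu$ projects nontrivially. By Satake's classification \cite[\S1.3]{Del79}, it is the domain of one of the groups
\[
\SU(a,b),\qquad\Sp_{2m}(\R),\qquad\SO^*(2m),\qquad\SO(2,m).
\]
Take any such description of $\ca D_0$, and let $V$ be the corresponding standard representation of the simply connected cover of $H_0$. Up to order, the numbers of positive and of negative weights of $\mu$ on $V$, counted with multiplicity, are
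\begin{equation}\label{equation:signs}
(a,b),\qquad(m,m),\qquad(m,m),\qquad(1,1),
\end{equation}
respectively. As $H_0$ is split, $V$ is defined over $L$. The homomorphism $T_L\to H_0$ lifts to the simply connected cover after an isogeny. So the weights of $T$ on $V$ form a multiset in $\Q^g$ that is stable under $W_g$, and they are not all zero.

Since $-1\in W_g$, the two numbers in \eqref{equation:signs} are equal. They are also at least $g$, because each nonzero $W_g$-orbit in $\Q^g$ contains at least $g$ vectors with positive coordinate sum. To see this, take a vector in the orbit with nonnegative coordinates. If its coordinates are not all equal, then it has at least $g$ distinct permutations. If they are all equal, then we may change the sign of any one of them.

Thus $\ca D_0$ is not the domain of any $\SO(2,m)$, and it is the domain of $\SU(m,m)$, $\Sp_{2m}(\R)$ or $\SO^*(2m)$ with $m\geq g\geq4$. The case $\SO^*(8)$ is excluded, because its domain is that of $\SO(2,6)$. So $\ca D_0$ appears in \eqref{equation:list}.
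\end{proof}

\section{Powers of typical CM abelian varieties}\label{section:density}

It remains to deduce Theorem \ref{theorem:density} from Theorem \ref{theorem:bound} and Proposition \ref{proposition:fixed}. Densities of sets of polynomials are taken with respect to $\ca P_g(y)$ as $y\to\infty$.

The Galois group of $f(x^2)$ is a subgroup of $W_g$, well defined up to conjugacy. Let $c$ be a conjugacy class of $W_g$ and $p$ an odd prime. We say that $f$ has \emph{type $c$ at $p$} if $f(x^2)$ is separable modulo $p$ and Frobenius acts on its roots by a signed permutation in $c$.

\begin{lemma}\label{lemma:sieve}
Let $\Sigma$ be an infinite set of odd primes, $c$ a conjugacy class of $W_g$, $m\geq1$ and $\varepsilon>0$. There is a finite subset $\Sigma_0\subset\Sigma$ such that the polynomials which have type $c$ at fewer than $m$ primes of $\Sigma_0$ have density less than $\varepsilon$.
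\end{lemma}

\begin{proof}
The coefficient vectors of the elements of $\ca P_g(y)$ are the lattice points in $\mathrm{diag}(y,y^2,\dots,y^g)\cdot\Omega$, for a fixed nonempty bounded open semialgebraic set $\Omega\subset\R^g$. So they become equidistributed modulo every fixed integer. In particular, the types at finitely many primes are asymptotically independent.

The type of $f$ at $p$ records the degree $d$ of each irreducible factor of $f$ modulo $p$, together with a sign that indicates whether its roots are squares in $\F_{p^d}$. The number of monic irreducible polynomials over $\F_p$ of degree $d$ and given sign is asymptotic to $p^d/2d$ as $p\to\infty$. Hence the density of the polynomials of type $c$ at $p$ is bounded below by a positive constant for all large $p$. Any sufficiently large finite set of large primes in $\Sigma$ will therefore do.
\end{proof}

\begin{lemma}\label{lemma:disjoint}
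Let $L/\Q$ be a finite Galois extension. For all $f$ outside a set of density zero, $K_f$ is a Weyl CM field whose Galois closure is linearly disjoint from $L$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma:sieve} to the odd primes that split completely in $L$, with $m=1$ and each class $c$. Outside a set of density zero, the Galois group of $f(x^2)$ over $L$ meets every conjugacy class of $W_g$, and hence equals $W_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:density}]
By Lemma \ref{lemma:disjoint}, we may restrict to polynomials $f$ for which $K_f$ is a Weyl CM field. Let $A$ have CM by $K_f$. As $A$ is simple, it has a power isogenous to a Jacobian only if it has a power isogenous to the Jacobian of a smooth curve. Let $c$ be the class of a $g$-cycle in $\mathfrak S_g\subset W_g$. If $f$ has type $c$ at $p$, then $p$ is admissible for $A$ by Lemma \ref{lemma:weyl}.

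Fix $\varepsilon>0$, and let $r$ be as in \eqref{equation:r}. Two applications of Lemma \ref{lemma:sieve} give integers $N_0\leq N_1$ with the following property. Outside a set of density less than $2\varepsilon$, the polynomial $f$ has type $c$ at some prime $p_0\leq N_0$, and at more than $5N_0^{2r}$ primes $p\leq N_1$. For these $f$, Theorem \ref{theorem:bound} shows that $A^n$ can be isogenous to the Jacobian of a smooth curve only if $n\leq12N_1^{4r}$. By Proposition \ref{proposition:fixed} and Lemma \ref{lemma:disjoint}, each of these finitely many values of $n$ occurs only for a set of polynomials of density zero. So the exceptions to the theorem have upper density at most $2\varepsilon$, for every $\varepsilon>0$.
\end{proof}

\begin{thebibliography}{dGFSh25}

\bibitem[BO21]{BO21}
J.~Berndt and C.~Olmos, \emph{The index conjecture for symmetric spaces}, J. Reine Angew. Math. \textbf{772} (2021), 187--222.

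\bibitem[CCO14]{CCO14}
C.-L.~Chai, B.~Conrad and F.~Oort, \emph{Complex multiplication and lifting problems}, Math. Surveys Monogr. 195, Amer. Math. Soc., 2014.

\bibitem[CO12]{CO12}
C.-L.~Chai and F.~Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. \textbf{176} (2012), 589--635.

\bibitem[Che26]{Che26}
J.~Chen, \emph{On the Coleman--Oort conjecture}, arXiv:2612.29287.

\bibitem[CLZ17]{CLZ17}
K.~Chen, X.~Lu and K.~Zuo, \emph{On a question of Ekedahl and Serre}, arXiv:1703.10377.

\bibitem[Del79]{Del79}
P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, Amer. Math. Soc., 1979, 247--289.

\bibitem[ES93]{ES93}
T.~Ekedahl and J.-P.~Serre, \emph{Exemples de courbes alg\'ebriques \`a jacobienne compl\`etement d\'ecomposable}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{317} (1993), 509--513.

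\bibitem[FM98]{FM98}
B.~Farb and H.~Masur, \emph{Superrigidity and mapping class groups}, Topology \textbf{37} (1998), 1169--1176.

\bibitem[dGFSc25]{dGFSc25}
O.~de Gaay Fortman and S.~Schreieder, \emph{Abelian varieties with no power isogenous to a Jacobian}, Compos. Math. \textbf{161} (2025), 1404--1457.

\bibitem[dGFSh25]{dGFSh25}
O.~de Gaay Fortman and A.~N.~Shankar, \emph{Powers of abelian varieties over $\overline{\mathbb Q(t)}$ not isogenous to a Jacobian}, arXiv:2511.19410.

\bibitem[Hai99]{Hai99}
R.~Hain, \emph{Locally symmetric families of curves and Jacobians}, in: Moduli of curves and abelian varieties, Vieweg, 1999, 91--108.

\bibitem[dJZ07]{dJZ07}
A.~J.~de Jong and S.-W.~Zhang, \emph{Generic abelian varieties with real multiplication are not Jacobians}, in: Diophantine geometry, CRM Series 4, Ed. Norm., Pisa, 2007, 165--172.

\bibitem[KLSS21]{KLSS21}
M.~Kisin, Y.~H.~J.~Lam, A.~N.~Shankar and P.~Srinivasan, \emph{Finiteness of reductions of Hecke orbits}, arXiv:2109.05147.

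\bibitem[Lub64]{Lub64}
J.~Lubin, \emph{One-parameter formal Lie groups over $\mathfrak p$-adic integer rings}, Ann. of Math. \textbf{80} (1964), 464--484.

\bibitem[LT65]{LT65}
J.~Lubin and J.~Tate, \emph{Formal complex multiplication in local fields}, Ann. of Math. \textbf{81} (1965), 380--387.

\bibitem[MZ20]{MZ20}
D.~Masser and U.~Zannier, \emph{Abelian varieties isogenous to no Jacobian}, Ann. of Math. \textbf{191} (2020), 635--674.

\bibitem[Oda69]{Oda69}
T.~Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 63--135.

\bibitem[Oor92]{Oor92}
F.~Oort, \emph{CM-liftings of abelian varieties}, J. Algebraic Geom. \textbf{1} (1992), 131--146.

\bibitem[Re01]{Re01}
R.~Re, \emph{The rank of the Cartier operator and linear systems on curves}, J. Algebra \textbf{236} (2001), 80--92.

\bibitem[SV87]{SV87}
K.-O.~St\"ohr and J.~F.~Voloch, \emph{A formula for the Cartier operator on plane algebraic curves}, J. Reine Angew. Math. \textbf{377} (1987), 49--64.

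\bibitem[Tsi12]{Tsi12}
J.~Tsimerman, \emph{The existence of an abelian variety over $\overline{\mathbb Q}$ isogenous to no Jacobian}, Ann. of Math. \textbf{176} (2012), 637--650.

\bibitem[Tsi18]{Tsi18}
J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. \textbf{187} (2018), 379--390.

\end{thebibliography}
\end{document}
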